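\documentclass[letterpaper,11pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}

\newsavebox{\testbox}
\newenvironment{test}[1]
 {\begin{center}\small\begin{lrbox}{\testbox}\begin{minipage}{15.5cm}\textbf{#1}\begin{enumerate}}
 {\end{enumerate}\end{minipage}\end{lrbox}\fbox{\usebox{\testbox}}\end{center}}

\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\ketbra}[1]{\lvert #1\rangle\!\langle #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Fid}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\CZ}{\mathit{CZ}}
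\newcommand{\CCZ}{\mathit{CCZ}}
\newcommand{\CS}{\mathit{CS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Self-Testing of Quantum Circuits in a Single Run}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the output distribution of any quantum circuit with $t$
gates, idle steps included, can be certified to error $\delta$ in a
single run of $t\polylog(t/\delta)$ untrusted devices. Honest devices
pass even when every component fails at a constant rate. Each measuring
device receives one bit and returns one bit, and we assume only that it
is isolated. In comparison, the circuit test of Magniez, Mayers, Mosca
and Ollivier needs a number of independent runs polynomial in $t$ and
$1/\delta$, and its robustness on $n$ qubits is $O((t+n)\eps^{1/8})$.

Our main tool is an exact simulation: two arbitrary isolated boxes,
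suitably queried, act as a trusted Pauli measurement on a qubit. It also
gives two tests of linear size, for fixed universal gate sets, whose
robustness is linear in the rejection probability $\eps$ and independent
of the circuit. The first bounds the error of the output distribution by
$3\eps$. The second certifies that a black box implements a given
circuit, complex gates included, with Choi infidelity at most $10\eps$,
up to global complex conjugation.
\end{abstract}

\section{Introduction}\label{intro}

A self-test lets a classical experimenter check quantum devices without
trusting any of them. Building on the EPR test of Mayers and
Yao~\cite{my98}, Magniez, Mayers, Mosca and Ollivier~\cite{mmmo06}
designed a self-test for any circuit of $t$ real gates on $n$ qubits. If
all their statistics are correct within $\eps$, the output distribution
is correct within $O((t+n)\eps^{1/8})$. To reach error $\delta$, their
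bounds call for about $tn(t+n)^8/\delta^8$ runs, and for statistics
accurate to about $(\delta/(t+n))^8$. They assume that each gate acts
only on its own wires, that the EPR sources are independent, and that
the devices behave identically in every run.

Later work improved the verification of outputs. With many isolated
provers, McKague~\cite{mck16} obtained a polynomial cost, and
Hajdu\v{s}ek, P\'erez-Delgado and Fitzsimons~\cite{hpf15} a cost of
order $t^4\log t$; see also~\cite{hh18}. Reichardt, Unger and
Vazirani~\cite{ruv13} showed that two provers suffice. Extending the
test of Natarajan and Vidick~\cite{nv17}, Coladangelo, Grilo, Jeffery
and Vidick~\cite{cgjv19} brought the two-prover cost down to
$O(t\log t)$ for decision problems. Their rigidity error is
$\eps^{\Omega(1)}$ for every circuit size, where $\eps$ is the
probability of failing the whole test, and they leave fault tolerance
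open. Under computational assumptions, a single prover can be verified
with quasilinear resources~\cite{hn26}, and sampling can be verified
with negligible error~\cite{samp26}.

Less is known about certifying the transformation itself. Sekatski,
Bancal, Wagner and Sangouard~\cite{sbws18} gave a general framework,
with robust tests for one-qubit and controlled two-qubit gates.
Boolean-phase gates are treated in~\cite{hbgy26}. The extension to
complex gates was posed as a problem in~\cite{mck10}.
Sarkar~\cite{sar25} certifies every unitary from exact statistics and
independent sources, and leaves robustness open.

The usual method is to prove first that the untrusted measurements are
\emph{approximately} ideal. For instance, Liu et al.~\cite{lhdzm26}
replace trusted Pauli measurements by untrusted ones at the price of
polynomially many rounds and an inverse polynomial noise tolerance; see
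also~\cite{akt26} for trusted preparations. We avoid this approximation
altogether.

Our assumptions are the following. (A1) The measuring devices, which we
call boxes, act on distinct subsystems, and during a run a box sends
nothing except its answer to the classical controller. (A2) The
controller is trusted, and its random bits are private and independent
of the devices. These correspond to hypotheses (H1), (H2) and (H4)
of~\cite{mmmo06}, with locality required of the measurements only. We
assume nothing about sources, gates or dimensions. On the other hand, we
use at least linearly many boxes in $t$, where~\cite{mmmo06} measures
$2n$ registers and~\cite{cgjv19} separates only two provers. If the
boxes have no memory, as in~\cite{mmmo06}, the same two can be reused
throughout.

The first contribution (Section~\ref{concepts}) is an apparatus made of
two boxes which, whatever the boxes do, \emph{exactly} simulates a
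trusted $X$ or $Z$ measurement. It needs no calibration, so it adds no
error to the tests that use it.

The second contribution (Sections~\ref{hypergraphs} and~\ref{robust}) is
robustness that is linear and does not depend on the circuit. If our
tests reject with probability $\eps$, then the output distribution is
correct within $3\eps$ (Theorem~\ref{output-thm}), and a black-box
circuit has infidelity at most $10\eps$ (Theorem~\ref{equiv-thm}). The
resulting number of uses of the black box is optimal up to a constant
factor.

The main contribution (Section~\ref{single}) is a test that uses one run
(Theorem~\ref{single-thm}). Its cost is polylogarithmic in $1/\delta$,
and it tolerates constant noise although each honest box measures a
single unprotected qubit. To our knowledge, no earlier unconditionally
sound test with a classical controller certifies the output distribution
of a general circuit at such a cost.

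Several ingredients are borrowed. The two observables of our apparatus
are those of Uffink's quadratic Bell inequality~\cite{uff02}. Splitting
one system between two boxes is the broadcast scenario
of~\cite{bhc21,sp25}, and the simulation we prove is what quantum key
distribution calls a squashing model~\cite{bml08}. We compute by
measurement~\cite{rb01} on a hypergraph state with $X$ and $Z$ only,
following Takeuchi, Morimae and Hayashi~\cite{tmh19}, and we use the
colouring test of Zhu and Hayashi~\cite{zh19}. The single-run test
adapts the traps of Fitzsimons and Kashefi~\cite{fk17}, the local trap
layout of Kashefi and Wallden~\cite{kw17}, and the idea of accepting
correctable errors from Fujii and Hayashi~\cite{fh17}. These
verification methods were all designed for a trusted quantum device.

\section{Testing Concepts}\label{concepts}

\subsection{Notation}
Hilbert spaces have arbitrary finite dimension, and bits are added
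modulo $2$. We write $X,Y,Z$ for the Pauli matrices and $H$ for the
Hadamard gate. We put $S=\mathrm{diag}(1,i)$, and $\CS,\CZ,\CCZ$ are the
usual controlled gates. The complex conjugate of $T$ is $\bar T$. We use
the states
\[
\ket{+}=\tfrac{1}{\sqrt2}(\ket0+\ket1),\qquad
\ket{y_\pm}=\tfrac{1}{\sqrt2}(\ket0\pm i\ket1),\qquad
\ket{\Phi}=2^{-n/2}\sum_{z\in\{0,1\}^n}\ket z\ket z .
\]
Our basic gate set is $\G=\{I,H,Z,\CZ,\CCZ\}$. Every wire of a circuit
meets at least one gate. Unless stated otherwise, wires start in
$\ket+$. An input $\ket x$ costs at most $2n$ more gates.

\subsection{Realizations and Soundness}
A \emph{box} is a Hilbert space with two Hermitian operators $A_0,A_1$
of norm at most $1$. On setting $j$, it returns the bit $a$ according to
the POVM element $(I+(-1)^aA_j)/2$. An \emph{apparatus} on a space
$\mathcal H$ consists of a channel from $\mathcal H$ to some
$\mathcal H_1\otimes\mathcal H_2$, called the \emph{splitter}, and a box
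on each factor.

Each of our tests has a set of vertices. A \emph{realization} consists
of an apparatus on a space $\mathcal H_v$ for each vertex $v$, and an
arbitrary state $\rho$ on $\bigotimes_v\mathcal H_v$. This state
accounts for all sources and gates. In one run, each apparatus is used
at most once.

\begin{definition}
A test that either rejects or returns a string is \emph{$\delta$-sound}
for a distribution $\pi$ if, for every realization,
$\Pr[\text{accept}]\cdot d_{\mathrm{TV}}(\pi',\pi)\le\delta$. Here $\pi'$
is the distribution of the string conditioned on acceptance, and
$d_{\mathrm{TV}}$ is the total variation distance.
\end{definition}
This holds in particular if $\Pr[\text{accept}]\,\pi'$ is a multiple of
$\pi$ plus a nonnegative part of mass at most $\delta$.

\subsection{Exact Simulation}
The controller uses an apparatus as follows. It puts $w=0$ to
\emph{measure $Z$} and $w=1$ to \emph{measure $X$}. It draws a uniform
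bit $r$, and sends $r$ to the first box and $r+w$ to the second. From
the answers $a,b$ it computes the outcome $a+b+r(r+w)$, and it makes no
other use of $r,a,b$. If the boxes have operators $A_j$ and $B_j$, the
two measurements have observables
\begin{equation}\label{hats}
\hat Z=\tfrac12(A_0\otimes B_0-A_1\otimes B_1),\qquad
\hat X=\tfrac12(A_0\otimes B_1+A_1\otimes B_0).
\end{equation}

In the \emph{ideal} apparatus, $A_0=B_0=Z$ and $A_1=B_1=X$, and the
splitter is the isometry
\begin{equation}\label{splitter}
\ket\phi\mapsto\tfrac1{\sqrt2}\bigl(\ket\phi\ket0+ZX\ket\phi\ket1\bigr).
\end{equation}
It maps $\ket0$ to $(\ket{00}-\ket{11})/\sqrt2$ and $\ket1$ to
$(\ket{01}+\ket{10})/\sqrt2$. On these two vectors, $Z\otimes Z$ and
$-X\otimes X$ act as $Z$, while $Z\otimes X$ and $X\otimes Z$ act as
$X$. So the ideal apparatus does measure $Z$ or $X$. Up to a channel, so
does every other apparatus.

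\begin{theorem}\label{sim-thm}
For every apparatus on $\mathcal H$ there is a channel $\Lambda$ from
$\mathcal H$ to $\C^2$ such that, for both $W=Z$ and $W=X$, measuring
$W$ with the apparatus has the POVM elements $\Lambda^*((I\pm W)/2)$.
\end{theorem}

\begin{proof}
The channel first applies the splitter. It then adds a qubit $\ket0$ to
each box. Replacing $A_j$ by $A_j\otimes Z+\sqrt{I-A_j^2}\otimes X$, and
$B_j$ likewise, leaves the POVM on $\mathcal H$ unchanged. So we may
assume $A_j^2=B_j^2=I$. Expanding the anticommutator of the operators
in~\eqref{hats} then gives
\[
4\{\hat Z,\hat X\}=\{B_0,B_1\}+\{A_0,A_1\}-\{A_0,A_1\}-\{B_0,B_1\}=0 .
\]
Hence $Q_Z=\sqrt{I-\hat Z^2}$ and $Q_X=\sqrt{I-\hat X^2}$ commute with
$\hat Z$, with $\hat X$ and with each other. Add two more qubits in the
state $\ket{00}$, and put
\[
\tilde Z=\hat Z\otimes Z\otimes Z+Q_Z\otimes X\otimes Z,\qquad
\tilde X=\hat X\otimes Z\otimes Z+Q_X\otimes I\otimes X .
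\]
The four summands anticommute pairwise. Therefore
$\tilde Z^2=\tilde X^2=I$ and $\{\tilde Z,\tilde X\}=0$. Moreover
$\bra{00}\tilde Z\ket{00}=\hat Z$ and $\bra{00}\tilde X\ket{00}=\hat X$.
Two anticommuting Hermitian involutions are unitarily equivalent to
$Z\otimes I$ and $X\otimes I$ on some space $\C^2\otimes J$. The channel
$\Lambda$ finally applies this unitary and discards $J$.
\end{proof}

The theorem can also be deduced from Uffink's inequality
$\langle\hat Z\rangle^2+\langle\hat X\rangle^2\le1$ and Ando's
description of operators of numerical radius one~\cite{and73}. As an
illustration, take boxes with fixed classical answers. Then one of
$\hat Z,\hat X$ is $\pm1$ and the other is $0$. Such boxes cannot fix
both outcomes; they merely supply an eigenstate of $Z$ or of $X$.

\begin{corollary}\label{sim-cor}
Given a realization, let $\sigma=(\bigotimes_v\Lambda_v)(\rho)$. For
every controller, even an adaptive and randomized one, the outcomes are
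distributed exactly as those of trusted $X$ and $Z$ measurements
on~$\sigma$.
\end{corollary}
\begin{proof}
Fix the controller's coins, other than the bits $r$. A list of outcomes
$(s_v)$ determines the bases $(W_v)$. By (A1) and (A2), its probability
is $\tr\bigl(\rho\bigotimes_v\Lambda_v^*((I+(-1)^{s_v}W_v)/2)\bigr)$.
\end{proof}

\subsection{Equivalence}
Consider physical wires $A^1,\dots,A^n$, each with an apparatus. Let
$U_i:A^i\to\C^2\otimes J^i$ be a Stinespring isometry of $\Lambda_i$.
Let $\Rc_i$ be a channel in the opposite direction that has
$U_i^\dagger$ among its Kraus operators, so that it undoes $U_i$. We
write $\Lambda,U,\Rc,J$ for the tensor products over $i$. These maps act
wire by wire and depend only on the apparatuses.

A channel $G$ on $\bigotimes_iA^i$ and a positive operator $\omega$ on
$J$ define a map on $n$ trusted qubits,
$G_\omega(\varrho)=\Lambda(G(\Rc(\varrho\otimes\omega)))$. Its Choi
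fidelity with a unitary $T$ is
\[
\Fid(G_\omega,T)=\bra\Phi(T^\dagger\otimes I)\,
\bigl[(G_\omega\otimes\id)(\ketbra\Phi)\bigr]\,(T\otimes I)\ket\Phi .
\]

\begin{definition}\label{equiv-def}
The channel $G$ is \emph{$\delta$-equivalent} to $T$ if there are
positive operators $\omega_+,\omega_-$ on $J$, of total trace $1$, such
that
\[
\Fid(G_{\omega_+},T)+\Fid(G_{\omega_-},\bar T)\ge1-\delta
\qquad\text{and}\qquad
\Fid(\id_{\omega_++\omega_-},I)\ge1-\delta .
\]
\end{definition}
This is the channel fidelity of~\cite{sbws18} with two changes. We allow
global complex conjugation, which no statistics can detect. We also
require that the same encoding and decoding give the identity when $G$
is removed. Unlike the operator norm used in~\cite{mmmo06}, the Choi
fidelity is an average over inputs. This is unavoidable when $G$ is an
unstructured black box, which may be wrong on just one of the $2^n$
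basis states.

\section{From Circuits to Hypergraphs}\label{hypergraphs}

\subsection{Construction}
Let $\Gamma$ be a hypergraph on $m$ vertices. Two vertices are
\emph{neighbours} if they share a hyperedge. For a hyperedge $h$, let
$Z_h$ multiply $\ket z$ by $(-1)^{\prod_{v\in h}z_v}$. With
$D=\prod_hZ_h$, the states
\[
\ket{\Gamma_e}=D\,Z^e\ket+^{\otimes m},\qquad e\in\{0,1\}^m,
\]
form an orthonormal basis. We regard $e$ as a pattern of errors. The
\emph{ideal realization} consists of $\ket{\Gamma_0}$ and ideal
apparatuses.

The observable $DX_vD$ has eigenvalue $(-1)^{e_v}$ on $\ket{\Gamma_e}$.
To measure it, one measures $v$ in $X$ and its neighbours in $Z$, and
computes from the outcomes the \emph{check bit}
$s_v+\sum_{h\ni v}\prod_{u\in h\setminus\{v\}}s_u$. Vertices of which no
two are neighbours can be checked in the same run.

To a circuit $C$ over $\G$, with $t$ gates and $n$ wires, we associate
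the following hypergraph $\Gamma(C)$.
\begin{enumerate}
\item Each gate has a vertex, called a \emph{port}, on each of its
wires. Each wire also has an \emph{output} vertex.
\item The ports of a gate $Z$, $\CZ$ or $\CCZ$ form a hyperedge.
\item Any two ports $u,v$ of a gate $\CCZ$ are joined by a path
$u,p,q,v$ through two new vertices. The pair $p,q$ is a \emph{switch}.
\item Each port of a gate $g$ is joined to the next port of its wire, or
to the output vertex, by a new path called a \emph{link}. It has three
edges if $g=H$ and two edges otherwise.
\end{enumerate}
A gate \emph{owns} its ports, its switches, the inner vertices of the
links that leave it, and any output vertices at which these links end.
Thus $m\le12t+n$.

Three colours suffice to give neighbours different colours. First give
distinct colours to the ports of each gate. Then proceed greedily, since
every other vertex has at most two neighbours.

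\subsection{Evaluation}
The controller runs $C$ by measuring the vertices. It keeps two bits
$\xi_i,\zeta_i$ for each wire $i$. They record a Pauli operator
$X^\xi Z^\zeta$ that acts on the data.

\begin{test}{Evaluation$(C)$}
\item Set $\zeta=0$ and draw $\xi\in\{0,1\}^n$ uniformly.
\item For each gate $g$ in order:
\begin{enumerate}
\item If $g=\CZ$ on wires $i,j$, add $\xi_j$ to $\zeta_i$ and $\xi_i$ to
$\zeta_j$.
\item If $g=\CCZ$, do the following for each pair $\{i,j\}$ of its
wires. Let $l$ be the third wire, and let $p,q$ be the switch of the
pair, with $p$ next to the port of $i$. Add $\xi_i\xi_j$ to $\zeta_l$.
If $\xi_l=0$, measure $p,q$ in $Z$ and add $(s_p,s_q)$ to
$(\zeta_i,\zeta_j)$. If $\xi_l=1$, measure $p,q$ in $X$ and add
$(s_q,s_p)$ to $(\zeta_i,\zeta_j)$.
\item For each wire $i$ of $g$, follow the link that leaves $g$, and
measure in $X$ each of its vertices except the last. After each outcome
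$s$, replace $(\xi_i,\zeta_i)$ by $(\zeta_i+s,\xi_i)$.
\end{enumerate}
\item Measure the output vertices in $Z$, and return the outcomes plus
$\xi$.
\end{test}

Let $\M$ be the channel from $m$ to $n$ qubits that performs Steps 1 and
2 with trusted measurements, undoes $X^\xi Z^\zeta$ on the output
vertices, and discards the classical record. By Corollary~\ref{sim-cor},
the returned string is distributed as a computational basis measurement
of $\M(\sigma)$.

Let $F(e)$ be the set of gates that own a vertex $v$ with $e_v=1$. For a
set $F$ of gates, let $\Pi_F$ project onto the span of the
$\ket{\Gamma_e}$ with $F(e)=F$. Let $\V_F$ be the span of the vectors
obtained from $C\ket+^{\otimes n}$ by replacing each gate of $F$ by an
arbitrary operator on the same wires.

\begin{lemma}\label{eval-lem}
\begin{enumerate}
\item[(a)] If Step 1 sets $\xi=0$ instead, then on the states
$D(\ket\phi\otimes\ket+^{\otimes(m-n)})$, with $\ket\phi$ on the first
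ports of the wires, each Kraus operator of $\M$ acts as a scalar
multiple of $\ket\phi\mapsto C\ket\phi$.
\item[(b)] For every positive operator $\sigma$ we have
$\M(\sigma)=\sum_F\M(\Pi_F\sigma\Pi_F)$, and the term indexed by $F$ is
supported on $\V_F$.
\end{enumerate}
\end{lemma}
The proof is in Appendix~\ref{eval-app}. By part (b), every realization
behaves as the ideal circuit with a \emph{classical} random set $F$ of
faulty gates. Different sets do not interfere, which is why our bounds
contain no square roots.

\subsection{Complex Gates}\label{complex}
Let $T$ be a circuit over $\G\cup\{S,\CS\}$. As in~\cite{aha03}, add a
\emph{phase wire}, and replace each controlled multiplication by $i$
with a controlled $XZ$ on that wire. This takes at most four gates of
$\G$. Since $XZ\ket{y_\pm}=\mp i\ket{y_\pm}$, the new circuit implements
\[
\tilde T=\bar T\otimes\ketbra{y_+}+T\otimes\ketbra{y_-}.
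\]
On two or more qubits, $H$, $S$ and $\CS$ generate a dense subgroup of
the unitary group modulo phases. By the Solovay--Kitaev theorem, any
gate on two or three qubits is therefore within $\nu$ in operator norm,
up to a phase, of a product of $\polylog(1/\nu)$ such
gates~\cite{ksv02}. A one-qubit gate is treated as a two-qubit gate.

\section{Robustness Independent of the Circuit}\label{robust}

\subsection{Output Testing}
The \textbf{Colour Test} picks one of the three colours uniformly. It
measures the vertices of that colour in $X$ and all others in $Z$. It
accepts if all the check bits of that colour are $0$. The ideal
realization is always accepted.

\begin{theorem}\label{output-thm}
Let $C$ be a circuit over $\G$ with output distribution $\pi$. If the
Colour Test rejects a realization with probability $\eps$, then the
output of Evaluation has distribution $(1-\lambda)\pi+\lambda\pi'$, for
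some distribution $\pi'$ and some $\lambda\le3\eps$. In particular it is
within $3\eps$ of $\pi$ in total variation distance.
\end{theorem}
\begin{proof}
Take $\sigma$ from Corollary~\ref{sim-cor}, and draw $e$ with
probability $\bra{\Gamma_e}\sigma\ket{\Gamma_e}$. The check bits of a
colour are distributed as the restriction of $e$ to that colour. Hence
$\lambda=\Pr[e\ne0]\le3\eps$. In Lemma~\ref{eval-lem}(b), the term
$F=\emptyset$ has trace $1-\lambda$ and is supported on the line spanned
by $C\ket+^{\otimes n}$.
\end{proof}

The constant $3$ is attained when $C$ is one gate $H$ with an error on
its port. For a direct comparison with~\cite{mmmo06}, suppose that each
check bit separately equals $1$ with probability at most $\eps$. The
same proof gives $\lambda\le m\eps$, so $O((t+n)\eps^{1/8})$ becomes
$O((t+n)\eps)$.

The devices may also keep a memory and communicate between runs, so that
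given the past they form an arbitrary realization. As in~\cite{hm15}, we
then hide the computation among the tests.

\begin{corollary}
Draw $\ell$ uniformly from $\{1,\dots,N\}$, run the Colour Test $\ell-1$
times, and run Evaluation if all of them accept. This test is
$(3/N)$-sound for $\pi$, even for devices with memory.
\end{corollary}
\begin{proof}
Let $f_j$ be the probability that, in a sequence of Colour Tests, the
first rejection occurs at run $j$. Condition on $\ell=j$, and apply
Theorem~\ref{output-thm} to each accepting history of $j-1$ runs. The
accepted output is a multiple of $\pi$ plus a part of mass at most
$3f_j$. Now average over $j$ and use $\sum_jf_j\le1$.
\end{proof}

\subsection{Circuit Testing}
We next test a physical circuit $G$ on wires $A^1,\dots,A^n$, for
example a sequence of gates as in~\cite{mmmo06}. It may be any channel.
Its specification is a circuit $T$ of $t$ gates over $\G\cup\{S,\CS\}$.
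As in~\cite{mmmo06}, we apply $G$ to halves of EPR pairs and undo it on
the other halves. Here the undoing is done by a certified computation,
so the whole circuit can be tested at once.

Let $C$ apply $H$ to wires $1,\dots,n$ and $I$ to the phase wire, and
then $\tilde T$. Add to $\Gamma(C)$ vertices $a_1,\dots,a_n$, with an
edge from $a_i$ to the first port of wire $i$. The new hypergraph is
still three-colourable and has $O(t+n)$ vertices; $D$ now refers to it.
The space of the vertex $a_i$ is the wire $A^i$. Let $u$ be the first
port of the phase wire. The ideal state is
$D(\ket{y_+}_u\otimes\ket{+\cdots+})$.

\begin{test}{Equivalence Test$(T)$: perform one of five experiments,
chosen uniformly}
\item[1--3.] For a colour $j\in\{1,2,3\}$, do not apply $G$. Accept if
every vertex of colour $j$, other than $u$, has check bit $0$.
\item[4--5.] For $W\in\{Z,X\}$, apply $G$, and perform Step 2 of
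Evaluation$(C)$ starting from $\xi=\zeta=0$. For each $i\le n$, measure
$a_i$ and the output vertex of wire $i$ in $W$. Accept if for every $i$
the two outcomes add up to $\xi_i$ when $W=Z$, and to $\zeta_i$ when
$W=X$.
\end{test}

\begin{theorem}\label{equiv-thm}
The ideal realization with $G=T$ is always accepted. If any realization
and any channel $G$ are rejected with probability $\eps$, then $G$ is
$10\eps$-equivalent to $T$.
\end{theorem}
\begin{proof}
The edge at $a_i$, followed by $H$ on wire $i$, creates an EPR pair. By
Lemma~\ref{eval-lem}(a), ideal devices in Experiments 4 and 5 thus
measure $(T\otimes\bar T)\ket\Phi=\ket\Phi$. Their check bits in
Experiments 1--3 vanish. This proves the first claim.

For the second claim we may assume $\eps<1/10$. Let
$\eps_1,\dots,\eps_5$ be the rejection probabilities of the five
experiments, so that their sum is $5\eps$. Apply to $\rho$ the isometry
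$U$ on the wires $A^i$, and the channel $\Lambda_v$ on every other
vertex. Let $\ket\psi$ purify the result. Let $\Pi$ project onto the
subspace where $DX_vD=1$ for all $v\ne u$. By Corollary~\ref{sim-cor},
\[
\alpha:=1-\bra\psi\Pi\ket\psi\le\eps_1+\eps_2+\eps_3 .
\]
The unit vector $\ket{\psi_0}=\Pi\ket\psi/\sqrt{1-\alpha}$ equals
$\sqrt{1-\alpha}\ket\psi+\sqrt\alpha\ket{\psi^\perp}$ for some unit
vector $\ket{\psi^\perp}$. Without the purifying system, its state is
$D(\omega\otimes\ketbra{+\cdots+})D$, for some state $\omega$ of $J$ and
the qubit $u$. We put $\omega_\pm=\bra{y_\pm}\omega\ket{y_\pm}$.

Consider the following process. Apply $\Lambda\circ G\circ\Rc$ to the
qubits $a_i$ and $J$. Apply $\M$, started from $\xi=0$, to the other
vertices, and discard the phase wire. Finally, test whether the
remaining $2n$ qubits are in the state $\ket\Phi$. Let $E$ be the POVM
element of the answer ``no''.

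On $\ket\psi$, the channel $\Rc$ undoes $U$. So these $2n$ qubits are in
the state that Experiments 4 and 5 measure. The two accepting projectors
of those experiments commute, and their product is $\ketbra\Phi$. Hence
$\bra\psi E\ket\psi\le\eps_4+\eps_5$. The triangle inequality for
$\norm{\sqrt E\,\cdot}$ gives
\[
\bra{\psi_0}E\ket{\psi_0}
\le\bigl(\sqrt{\eps_4+\eps_5}+\sqrt\alpha\bigr)^2
\le2(\eps_1+\dots+\eps_5)=10\eps .
\]

On $\ket{\psi_0}$, apply $\M$ first and discard the phase wire. By
Lemma~\ref{eval-lem}(a), this leaves
\[
(I\otimes\bar T)\ketbra\Phi(I\otimes\bar T)^\dagger\otimes\omega_+
+(I\otimes T)\ketbra\Phi(I\otimes T)^\dagger\otimes\omega_- .
\]
We have $(I\otimes\bar T)^\dagger\ket\Phi=(T\otimes I)\ket\Phi$, and
likewise with $T$ and $\bar T$ exchanged. Therefore
$1-\bra{\psi_0}E\ket{\psi_0}=\Fid(G_{\omega_+},T)+\Fid(G_{\omega_-},\bar T)$,
which gives the first condition of Definition~\ref{equiv-def}.

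For the second condition, note that $\Rc$ followed by $U$ has the
projector $UU^\dagger$ as a Kraus operator. This projector fixes
$\ket\psi$, so $\bra{\psi_0}UU^\dagger\ket{\psi_0}\ge1-\alpha$. The
channel thus preserves $\ket{\psi_0}$ with probability at least
$(1-\alpha)^2\ge1-10\eps$. Up to a unitary that acts neither on the
qubits $a_i$ nor on $J$, the vector $\ket{\psi_0}$ is $\ket\Phi$
tensored with a purification of $\omega_++\omega_-$. Hence
$\Fid(\id_{\omega_++\omega_-},I)\ge1-10\eps$.
\end{proof}

With independent identical runs, $\lceil10\ln(1/\gamma)/\delta\rceil$
repetitions therefore reject, with probability at least $1-\gamma$,
every $G$ that is not $\delta$-equivalent to $T$. For $\delta\le1/4$ this
is optimal up to a constant factor, even with trusted measurements.
Indeed, let $G$ apply $T$ with probability $1-2\delta$ and otherwise
output a fixed state. The first sum in Definition~\ref{equiv-def} is
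then at most $1-3\delta/2$. Yet a test that always accepts $T$, and uses
$G$ at most $N$ times, accepts with probability at least
$(1-2\delta)^N$.

\begin{corollary}
Let $T$ be a circuit on $n\ge2$ wires with $t$ arbitrary gates on at
most three qubits, and let $0<\nu<1/2$. There is a test with
$t\polylog(t/\nu)$ boxes that rejects ideal devices with probability at
most $\nu^2$, and for which rejection probability $\eps$ implies that
$G$ is $(20\eps+2\nu^2)$-equivalent to $T$.
\end{corollary}
\begin{proof}
Use the test for a circuit $T'$ over $\G\cup\{S,\CS\}$ that is within
$\nu$ of $T$ up to a phase. The projectors onto $(T\otimes I)\ket\Phi$
and $(T'\otimes I)\ket\Phi$ differ by at most $\nu$ in norm, and so do
their conjugates. This gives the first claim. It also shows that passing
from $T'$ to $T$ increases the square root of the infidelity by at most
$\nu$. Finally $(\sqrt{10\eps}+\nu)^2\le20\eps+2\nu^2$.
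\end{proof}

\section{Testing a Circuit in a Single Run}\label{single}

\subsection{Construction}
The tests above reject as soon as they see one error, and they compute
and check in different runs. We now remove both restrictions. We make
the circuit fault tolerant, so that a wrong output requires many errors.
We then hide checks next to every gate, so that many errors raise many
alarms.

A circuit is \emph{layered} if its gates are arranged in time steps, and
each wire meets one gate, possibly $I$, in every step from its first to
its last. Suppose that the gates of a circuit are the leaves of a family
of trees of depth $k$. A \emph{witness} is a set of $2^k$ gates obtained
by choosing a root, two of its children, two children of each of these,
and so on. A set of gates is \emph{sparse} if it contains no witness. We
use the threshold theorem in the following form.

\begin{proposition}[Aharonov and Ben-Or {\cite[Sections 4 and 7]{ab08}}]\label{ft-prop}
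There are a constant $\Delta$ and a CSS code with the following
property. From a layered circuit $C^0$ of $t_0$ gates over $\G$ and an
integer $k\ge1$, one can construct a layered circuit $C$ over $\G$ whose
gates are the leaves of $O(t_0)$ trees of depth $k$, with at most
$\Delta$ children per node. If Pauli operators are inserted after the
gates of a sparse set, the output of $C$ is a linear combination of
vectors $P\ket\psi\otimes\ket\chi$. Here $\ket\psi$ is the output of
$C^0$ encoded in the $k$-fold concatenated code, $P$ is a Pauli operator
that level-by-level decoding corrects, and $\ket\chi$ is a state of the
discarded wires.
\end{proposition}

This is their recursive simulation without measurements, stopped before
the final decoding. The nodes of the trees are their rectangles. Their
gate set also contains $S$, but the procedures for the other gates and
for error correction do not use it. Each of their remaining gates is a
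bounded product of gates of $\G$, which only affects $\Delta$.

\begin{lemma}\label{sparse-lem}
Let $F$ be a sparse set of gates of $C$. Measuring any unit vector of
$\V_F$ in the computational basis, and decoding classically, gives
exactly the output distribution $\pi^0$ of $C^0$.
\end{lemma}
\begin{proof}
Pauli operators span all operators, so $\V_F$ lies in the span of the
vectors $P\ket\psi\otimes\ket\chi$. Let $E_z$ project onto the strings
that decode to $z$, and let $\ket{\psi_z}$ be the component of
$\ket\psi$ along the encoding of $\ket z$. Then
$E_zP\ket\psi=P\ket{\psi_z}$. For correctable $P$ and $P'$, the
compression of $P'^\dagger P$ to the code space is a scalar. So
$\bra\psi P'^\dagger E_zP\ket\psi=\pi^0(z)\bra\psi P'^\dagger P\ket\psi$,
and the claim follows by linearity.
\end{proof}

Now let $T$ be a circuit of $t$ arbitrary gates on at most three qubits,
in which every wire meets a gate, possibly $I$, at every time step. Let
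$\pi$ be its output distribution on an input $\ket x$, and let
$0<\delta<1/2$. Give each wire an idle partner, and approximate $T$
within $\delta/2$ over $\G\cup\{S,\CS\}$. Make this circuit real as in
Section~\ref{complex}. To keep the gates parallel, give each wire its
own phase wire, as in~\cite{mmg09}, with all phase wires in the joint
state $(\ket{y_+\cdots y_+}+\ket{y_-\cdots y_-})/\sqrt2$. This state is
prepared from $\ket0$ by a binary tree of the maps~\eqref{splitter},
which send $\ket{y_\pm}$ to $\ket{y_\pm}\ket{y_\pm}$.

Conjugating a circuit does not change its output distribution on
$\ket x$. So we obtain a layered circuit $C^0$ over $\G$ with
$t_0=t\polylog(t/\delta)$ gates, whose output on the original wires is
within $\delta/2$ of $\pi$. Let $C$ be given by
Proposition~\ref{ft-prop}, where $d=2^k$ is the least power of two above
a sufficiently large constant times $\log(t_0/\delta)$.

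We enlarge $\Gamma=\Gamma(C)$ to a hypergraph $\Gamma^*$. The ports and
switches of one gate form a \emph{core}, and each output vertex is a
core by itself. Take two copies, labelled $0$ and $1$, of every core
with its hyperedges. Replace each link by four copies, one from each
copy of its first core to each copy of its second. A gate owns all
copies of the vertices that it owned. Every vertex has at most eight
neighbours.

A bit $\kappa_c$ for each core $c$ selects one copy of each core, and
thereby one copy of each link. We call the selected vertices
\emph{live}. They span a copy of $\Gamma$. Every hyperedge that contains
both live and non-live vertices is an ordinary edge, whose live end is a
port or an output vertex.

\subsection{An Example}
Let $C$ be the single gate $H$, whose correct output is $0$. Then
$\Gamma$ is a path from a port $u$ to an output vertex $v$. The graph
$\Gamma^*$ has vertices $u_0,u_1,v_0,v_1$ joined by four paths. If $u_0$
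and $v_0$ are live, the computation runs along the path between them,
and the path from $u_1$ to $v_1$ is free for checks.

A source that wants the output $1$ can put an error on $u_0$. This works
when $u_0$ is live, and it can be seen when $u_0$ is not. By
Corollary~\ref{sim-cor}, the boxes cannot help the source, since the
state $\sigma$ does not depend on which of the two cases occurs.

\subsection{The Test and its Analysis}
The absolute constant $\beta>0$ is fixed in the proof below.

\begin{test}{Single-Run Test$(T,x,\delta)$}
\item Draw a uniform bit $\kappa_c$ for each core, and toss a fair coin
for each vertex of $\Gamma^*$. A vertex is a \emph{trap} if neither it
nor any of its neighbours is live, its coin shows heads, and the coins
of its neighbours show tails.
\item Measure the traps in $X$ and the other non-live vertices in $Z$. A
gate raises an \emph{alarm} if it owns a trap with check bit $1$.
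\item Run Evaluation$(C)$ on the live vertices, adding to the outcome of
each port the outcomes of its non-live neighbours.
\item Reject if some witness contains at least $\beta d$ gates that
raised an alarm. Otherwise decode the result of Step 3, and return the
bits of the original wires.
\end{test}

The maximum over witnesses in Step 4 is computed from the leaves
upwards, by adding at each node the two largest values among its
children. Steps 2 and 3 can be interleaved so that the boxes are queried
layer by layer, in an order that does not depend on the coins.

Hyperedges only join equal or consecutive layers. So the ideal state can
also be prepared layer by layer, and each qubit takes part in a bounded
number of \emph{operations}: preparations, gates, waiting steps and
measurements. We say that the ideal realization has \emph{noise of rate
$\eta$} if a random set of operations is faulty, independently of the
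controller's coins, and any $j$ given operations are all faulty with
probability at most $\eta^j$. A faulty operation is replaced by an
arbitrary one on the same subsystems, and a faulty box is an arbitrary
box. The result is again a realization.

\begin{theorem}\label{single-thm}
There is a constant $\eta_0>0$ such that the following holds for all
$T$, $x$ and $\delta$ as above.
\begin{enumerate}
\item Single-Run Test$(T,x,\delta)$ is $\delta$-sound for the output
distribution $\pi$ of $T$ on $\ket x$.
\item The ideal realization with noise of rate at most $\eta_0$ is
accepted with probability at least $1-\delta$.
\item The test uses $t\polylog(t/\delta)$ boxes, once each. The ideal
realization has a bounded number of operations per box.
\end{enumerate}
\end{theorem}

\begin{proof}
The circuit $C$ has $O(t_0\Delta^k)=O(t_0d^{\log_2\Delta})$ gates, and
each gate owns a bounded number of vertices. This proves the third
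claim.

\emph{Locality.} Each vertex $v$ is a trap with probability at least
$2^{-11}$. Indeed, fixing at most two bits $\kappa_c$ makes $v$ and its
neighbours non-live, and at most nine coins are involved. This event
depends on a bounded number of random bits, each of which affects a
bounded number of vertices.

For a gate $g$, let $O_g$ be the set of operations that touch a vertex
owned by $g$ or a neighbour of such a vertex, their apparatuses
included. Each $O_g$ has bounded size and meets a bounded number of the
others. By greedy selection, there is thus an absolute constant $L$ with
three properties. Among any $j$ vertices, at least $j/L$ are traps
independently of each other. Among any $j$ gates, at least $j/L$ have
pairwise disjoint sets $O_g$. Finally $|O_g|\le L$ for all $g$. We put
$\beta=2^{-12}/L$.

\emph{Soundness.} By Corollary~\ref{sim-cor}, we may assume trusted
measurements on a state $\sigma$ that does not depend on Step 1. Fix the
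choices of Step 1. For a list $s$ of outcomes of Step 2, let $\bra s$ be
the corresponding product bra on the non-live vertices. For a live
vertex $v$, let $b_v(s)$ be the sum of the outcomes of its non-live
neighbours. These neighbours are not traps, so they were measured in
$Z$. Step 3 amounts to running Evaluation on $N_s\sigma N_s^\dagger$,
where $N_s=Z^{b(s)}\bra s$. The factor $Z^{b(s)}$ cancels the edges
between live and non-live vertices. Hence
\begin{equation}\label{live}
N_s\ket{\Gamma^*_e}\ \text{ is a scalar multiple of }\
\ket{\Gamma_{e|\mathrm{live}}} .
\end{equation}

Apply Lemma~\ref{eval-lem}(b) to each $N_s\sigma N_s^\dagger$. By
Lemma~\ref{sparse-lem}, the terms with $F$ sparse contribute a multiple
of $\pi^0$. The other terms have mass $\tr(\Pi N_s\sigma N_s^\dagger)$,
where $\Pi$ is the sum of the $\Pi_F$ with $F$ not sparse.
By~\eqref{live} we have $\Pi N_s=N_s\Pi'$, where $\Pi'$ projects onto
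the span of the $\ket{\Gamma^*_e}$ for which $F(e|\mathrm{live})$ is not
sparse.

Acceptance depends only on the check bits of the traps. So the sum of
$N_s^\dagger N_s$ over the accepted lists $s$ projects onto the span of
the $\ket{\Gamma^*_e}$ whose bits on the traps lead to acceptance. Both
projectors are diagonal in the basis $(\ket{\Gamma^*_e})_e$. The total
mass of the accepted terms with $F$ not sparse is therefore
\begin{equation}\label{mass}
\sum_e\bra{\Gamma^*_e}\sigma\ket{\Gamma^*_e}\,
\Pr\bigl[\,e\text{ is accepted and }F(e|\mathrm{live})\text{ is not sparse}\,\bigr],
\end{equation}
where the probability is over Step 1.

Fix $e$ for which this probability is nonzero. Then there is a witness,
which we choose as a function of $e$ alone, each of whose $d$ gates owns
a vertex $v$ with $e_v=1$. Choose one such vertex for each of these
gates. Keep at least $d/L$ of them that are traps independently. The
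number of traps among them has mean at least $2\beta d$, and each of
these traps raises an alarm at a different gate of the witness. By the
Chernoff bound, $e$ is accepted with probability at most
$\exp(-\beta d/4)$. Our choice of $d$ thus makes~\eqref{mass} at most
$\delta/2$. Adding the approximation error $\delta/2$ proves the first
claim.

\emph{Completeness.} Let $v$ be a trap owned by $g$, and suppose that no
operation of $O_g$ is faulty. Postpone all splitters and measurements to
the end. During the preparation, the state is stabilized by
$X_v\prod_hZ_{h\setminus\{v\}}$, where $h$ ranges over the hyperedges
containing $v$ that have been applied so far, and $Z_\emptyset=-I$.
Faulty operations act outside the support of this operator. So the check
bit of $v$ is $0$. Thus an alarm at $g$ requires a fault in $O_g$.

If the test rejects, some witness therefore has a subset of at least
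$\beta d/L$ gates whose sets $O_g$ are disjoint and each contain a
fault. For a given subset and $L\eta_0\le1$, this has probability at
most $(L\eta_0)^{\beta d/L}$. There are $O(t_0)\Delta^{2d}$ witnesses,
each with $2^d$ subsets. The probability of rejection is at most
\[
O(t_0)\bigl(2\Delta^2(L\eta_0)^{\beta/L}\bigr)^d .
\]
Choose $\eta_0$ so that the expression in brackets is at most $1/2$. The
bound is then $O(t_0)2^{-d}\le\delta$.
\end{proof}

We have not tried to optimize $\eta_0$, and the value given by this
proof is very small. We leave open whether the same guarantees can be
obtained from a bounded number of boxes that keep a memory during the
run.

\appendix

\section{Proof of Lemma~\ref{eval-lem}}\label{eval-app}

The gates $Z_h$ commute with each other and with measurements outside
$h$. We may therefore apply each of them just before it is needed. The
data then occupy one vertex per wire, in a vector that we write as
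$X^\xi Z^\zeta\ket\phi$. We call $\ket\phi$ the \emph{logical} state.

Fix the record $\tau$, which consists of the initial $\xi$ and all the
outcomes of Step 2. Let $M_\tau$ be the corresponding Kraus operator of
$\M$. We follow the logical state on the input $\ket{\Gamma_e}$. A
\emph{wire vertex} is a vertex outside the switches. For such a vertex
$v$, let $\xi_v$ be the bit $\xi$ of its wire when the data reach $v$.
The symbol $\pm$ denotes a sign that depends on $\tau$ but not on $e$.

\paragraph{Start.} At a first port $v$ we have
$Z^{e_v}\ket+=(-1)^{e_v\xi_v}X^{\xi_v}Z^{e_v}\ket+$. So the error gives
the sign $(-1)^{e_v\xi_v}$ and the logical operator $Z^{e_v}$.

\paragraph{Links.} Let the data be on $u$, and let $v$ be the next
vertex, in the state $Z^{e_v}\ket+$. Applying the edge and measuring $u$
in $X$ with outcome $s$ moves the data to $v$, through the operator
$2^{-1/2}Z^{e_v}X^sH$. With $(\xi',\zeta')=(\zeta+s,\xi)$ we have
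$\xi'=\xi_v$ and
\[
Z^{e_v}X^sH\,X^\xi Z^\zeta
=\pm(-1)^{e_v\xi_v}X^{\xi'}Z^{\zeta'}\,Z^{e_v}H .
\]
So each edge applies a logical $H$, and the error again gives
$(-1)^{e_v\xi_v}$ and a logical $Z^{e_v}$. Without errors, a link with
three edges applies $H$, and a link with two edges applies $I$.

\paragraph{Diagonal gates.} A physical basis state $\ket y$ of the ports
corresponds to the logical basis state $\ket z$ with $z=y+\xi$. For a
gate $Z$, the physical phase $(-1)^{y_1}$ equals $\pm(-1)^{z_1}$. For a
gate $\CZ$, we have $y_1y_2=z_1z_2+\xi_2z_1+\xi_1z_2+\xi_1\xi_2$, and
Step 2(a) absorbs the linear terms into $\zeta$.

Consider now a path $u,p,q,v$ through a switch. Measuring $p$ and $q$ in
$Z$ multiplies $\ket y$ by
\begin{equation}\label{zmode}
\tfrac12(-1)^{y_us_p+s_ps_q+s_qy_v+e_ps_p+e_qs_q}.
\end{equation}
Measuring them in $X$ multiplies $\ket y$ by
\begin{equation}\label{xmode}
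\tfrac14\sum_{a,b\in\{0,1\}}(-1)^{a(y_u+s_p+e_p)+ab+b(y_v+s_q+e_q)}
=\tfrac12(-1)^{(y_u+s_p+e_p)(y_v+s_q+e_q)}.
\end{equation}
Without errors, the hyperedge of a gate $\CCZ$ and its three switches
therefore give, up to a constant, the exponent
\[
y_1y_2y_3+\xi_3y_1y_2+\xi_2y_1y_3+\xi_1y_2y_3+\ell_1y_1+\ell_2y_2+\ell_3y_3 .
\]
Here $\ell_i$ is the sum of the two outcomes that Step 2(b) adds to
$\zeta_i$. Up to a constant, this exponent equals
\[
z_1z_2z_3+(\xi_2\xi_3+\ell_1)z_1+(\xi_1\xi_3+\ell_2)z_2+(\xi_1\xi_2+\ell_3)z_3 .
\]
Step 2(b) absorbs the linear terms, which leaves a logical $\CCZ$.

By~\eqref{zmode}, errors on a switch measured in $Z$ only give a sign,
with exponent $e_ps_p+e_qs_q$. By~\eqref{xmode}, errors on a switch
measured in $X$ give the logical operator $Z_u^{e_q}Z_v^{e_p}$, and a
sign with exponent $e_p(s_q+\xi_v)+e_q(s_p+\xi_u)+e_pe_q$. Let
$\theta(e,\tau)$ be the sum of these exponents over all switches.

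\paragraph{Conclusion.} The computations for links and diagonal gates
hold for any logical state. With no errors and initial $\xi=0$, they
prove part (a). In general they give
\begin{equation}\label{kraus}
M_\tau\ket{\Gamma_e}
=\pm2^{-m/2}\,(-1)^{\theta(e,\tau)+\sum_ve_v\xi_v}\;
C_{e,\tau}\ket+^{\otimes n},
\end{equation}
where the sum is over the wire vertices. The circuit $C_{e,\tau}$ is $C$
with Pauli operators inserted just before or after the gates of $F(e)$.
So the vector~\eqref{kraus} lies in $\V_{F(e)}$, which proves the claim
about supports. Note that $C_{e,\tau}$ depends on $\tau$ only through
the bases chosen for the switches that carry an error.

It remains to show that
$\sum_\tau M_\tau\ket{\Gamma_e}\!\bra{\Gamma_{e'}}M_\tau^\dagger=0$
whenever $F(e)\ne F(e')$. The signs $\pm$ cancel in each term. Along a
link, the outcome $s$ and the new bit $\xi_v=\zeta+s$ determine each
other, given the past. We may thus take as free coordinates of $\tau$
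the bits $\xi_v$ of all wire vertices and the outcomes of all switch
vertices.

First fix the bits $\xi_v$. This fixes all the bases, and hence
$C_{e,\tau}$ and $C_{e',\tau}$. If $e$ and $e'$ differ on a switch, then
$\theta(e,\tau)+\theta(e',\tau)$ is a nonconstant affine function of the
switch outcomes. The sum over these outcomes then vanishes.

Suppose instead that $e$ and $e'$ agree on all switches, so that the
terms $\theta$ cancel. By symmetry, assume that there is a gate
$g\in F(e)\setminus F(e')$. Then $e'$ vanishes on all the vertices owned
by $g$. So the switches of $g$ carry no error in either pattern, and $g$
owns a wire vertex $v$ with $e_v=1$ and $e'_v=0$. The bit $\xi_v$ can
only select the basis of a switch of $g$. Hence neither $C_{e,\tau}$ nor
$C_{e',\tau}$ depends on it. It occurs only in the factor
$(-1)^{\xi_v}$, and the sum over $\xi_v$ vanishes. This proves part (b).
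\qed

\end{document}
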